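\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}
\declaretheorem[numberlike=theorem]{claim}
\declaretheorem[numberlike=theorem]{fact}
\declaretheorem[numberlike=theorem,style=remark]{remark}

\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Approximate Matroid Intersection in $\tilde O(n/\eps)$ Independence Queries\\ via a Momentum Algorithm}
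\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matroid intersection problem asks for a largest, or heaviest, set that is independent in two matroids on the same $n$ elements. Let $r$ be the largest size of such a set. We give a randomized algorithm for this problem in which the weights of the elements move with momentum, and we show that its trajectory can be followed with few independence queries. We obtain:\footnote{$\tilde O(\cdot)$ hides factors polylogarithmic in $n/\eps$.}
\begin{itemize}
\item A $(1-\eps)$-approximation with $\tilde O(n/\eps)$ independence queries. This removes the second term from the $\tilde O(n/\eps+r/\eps^5)$ bound of Blikstad and Tu (2025), and improves the $\tilde O(n/\eps^2)$ bound of Huang and Kobayashi (2026).
\item The same bound for arbitrary real weights, with no dependence on their range. This improves the $\tilde O(n/\eps^2)$ bound of Terao (2026).
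\end{itemize}
Up to logarithmic factors, both results match the best bounds known for all $\eps$ with the stronger rank oracle.
\end{abstract}

\section{Introduction}

\paragraph{Matroid Intersection.}
Let $\M_1=(V,\I_1)$ and $\M_2=(V,\I_2)$ be matroids on a ground set of size $n$. In \emph{matroid intersection} we want a set $S\in\I_1\cap\I_2$ of maximum size, and we write $r$ for this size. In the \emph{weighted} problem we maximize $w(S)=\sum_{e\in S}w_e$ for given weights $w$. Bipartite matching, branchings and spanning tree packing are special cases. This paper is about the cost of getting within a factor $1-\eps$ of the optimum.

\paragraph{Oracle Models.}
An \emph{independence} query asks whether a set is independent in one of the matroids. A \emph{rank} query asks for the size of its largest independent subset. With rank queries, a $(1-\eps)$-approximation costs $O(n\log n/\eps)$, both without weights~\cite{CLSSW19} and with weights~\cite{HK26}. The algorithms behind this bound find a replacement for a deleted element by binary search. Independence queries do not support that search, and the known near-linear algorithms for them pay a higher power of $1/\eps$.

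\paragraph{A Momentum Algorithm.}
As in the auction algorithm of Blikstad and Tu~\cite{BT25}, we split the weight of each element between the two matroids and look at the two greedy solutions. An auction changes the split of an element when the solutions disagree on it. In our algorithm the disagreement changes a \emph{momentum}, and the momentum moves the split. The duality gap plays the role of potential energy, and approximate conservation of energy shows that one run shrinks the gap by a constant factor.

A run consists of very many tiny steps, so we cannot afford to recompute the greedy solutions after each one. However, during a short block of steps only elements that are close to a tie can enter or leave these solutions, and all others can be contracted or deleted. The difficulty is that the dynamics might create many near-ties. To prevent this, we occasionally resample one coordinate of the split from a Gibbs distribution. If near-ties are more frequent than they would be in equilibrium, resampling lowers the free energy, and the free energy can drop by only $\tilde O(n)$ over the whole run.

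This gives a fractional solution. To round it, we alternate random perturbations with further runs until the remaining ties form a forest.

\paragraph{Our Results.}
Our first result is that $\tilde O(n/\eps)$ independence queries suffice for all $r$ and $\eps$.

\begin{restatable}{theorem}{Unweighted}\label{thm:unweighted}
There is a Las Vegas algorithm that computes an $S\in\I_1\cap\I_2$ with $|S|\ge(1-\eps)r$ using $O(n\log^7 n/\eps)$ independence queries in expectation.
\end{restatable}

The previous bounds were $O(n\log n/\eps+r\log^3n/\eps^5)$~\cite{BT25}, $O(n\log r/\eps^2)$~\cite{HK26}, and $\tilde O(n\sqrt r/\eps)$~\cite{Bli21}. Theorem~\ref{thm:unweighted} is a special case of our second result, for which the previous bound was $O(n\log^2 n/\eps^2)$~\cite{Ter26}.

\begin{restatable}{theorem}{Weighted}\label{thm:weighted}
There is a Las Vegas algorithm that, given $w\in\R^V$ and $\eps\in(0,1/2]$, computes a common independent set of weight at least $1-\eps$ times the maximum, using $O(n\log^7(n/\eps)/\eps)$ independence queries in expectation.
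\end{restatable}

\begin{remark}
Suppose that one can augment a common independent set, or certify that it is maximum, with $T\ge n$ queries. Theorem~\ref{thm:unweighted} with $\eps\approx\sqrt{n/(rT)}$ then gives an exact algorithm with $\tilde O(\sqrt{nrT}+T)$ queries. The bound $T=\tilde O(n\sqrt r)$ of~\cite{BBMN21} recovers the $\tilde O(nr^{3/4})$ bound of~\cite{Bli21}, and $T=\tilde O(n)$ would give $\tilde O(n\sqrt r)$.
\end{remark}

Our theorems bound queries only. The remaining work consists of $\mathrm{poly}(n/\eps)$ operations on real numbers, including sampling from piecewise exponential densities, and we do not claim near-linear running time. The algorithms of~\cite{HK26,Ter26} are deterministic and have fewer logarithmic factors, so they remain preferable for constant $\eps$. We do not prove a matching lower bound. In particular, we leave open whether a randomized algorithm can achieve a sublinear dependence on $1/\eps$.

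\paragraph{Related Work.}
Polynomial algorithms for matroid intersection go back to Edmonds~\cite{Edm70}, and weight splitting to Frank~\cite{Fra81}. Subquadratic approximation algorithms with independence queries were developed in~\cite{CLSSW19,Bli21,Qua24}. The first near-linear one~\cite{BT25} combines an auction with Quanrud's sparsification~\cite{Qua24}. Dudeja and Grilnberger~\cite{DG26} reduced the weighted problem to the unweighted one at a cost exponential in $1/\eps$, which the auction of~\cite{Ter26} avoids. For exact weighted algorithms see~\cite{EN26}.

We borrow several ideas. Hamiltonian dynamics have been used to accelerate smooth convex optimization~\cite{FW25}, and Wang et al.~\cite{WSFMWW26} showed that averaging the trajectory gives a guaranteed descent. Our Lemma~\ref{lem:progress} is an argument of this kind. An $\ell_1$ kinetic energy is used in discontinuous Hamiltonian Monte Carlo~\cite{NDL20}. Recursive contraction and deletion over blocks of updates is Eppstein's technique for offline minimum spanning trees~\cite{Epp94}, and binary search in fundamental circuits is from~\cite{Ngu19,CLSSW19}. Our rounding is inspired by the isolation lemma~\cite{MVV87} and its multi-round versions~\cite{FGT16,GT17}. The main new step is to bound the number of queries by the drop in free energy.

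\section{Preliminaries}\label{sec:prelim}

Inequalities, absolute values and the minimum $\wedge$ of vectors are taken coordinatewise. We delete elements of nonpositive weight and elements that are loops in either matroid, and we assume $n\ge2$. Logarithms are natural unless a base is shown.

\paragraph{Maximum Weight Independent Set.}
For a matroid $\M=(V,\I)$ and $z\in\R^V$, let $f(z)=\max_{S\in\I}z(S)$. Order the elements by decreasing $z_e$, breaking ties by a fixed order. The \emph{greedy set} $S(z)$ consists of the elements of positive weight that are not spanned by the elements before them. It attains $f(z)$, can be found with $n$ queries, and $\one_{S(z)}$ is a subgradient of $f$ at $z$.

If $e$ is not a loop, its \emph{threshold} $\theta_e(z)$ is the largest $\tau>0$ such that $\{u\ne e:z_u\ge\tau\}$ spans $e$, or $0$ if there is no such $\tau$. The following is immediate from the definitions.

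\begin{fact}\label{fact:greedy}
\begin{enumerate}[(a),nosep]
\item If $e\in S(z)$, this remains true after raising $z_e$ or lowering other coordinates.
\item $\theta_e(z)$ does not depend on $z_e$ and is nondecreasing in $z$. We have $e\in S(z)$ if $z_e>\theta_e(z)$, and $e\notin S(z)$ if $z_e<\theta_e(z)$.
\item If $z\le z'$, then $|S(z)|\le|S(z')|$.
\end{enumerate}
\end{fact}

Consider a box $Q=\{z':|z'-z|\le\rho\}$, where $\rho\in\R^V_{\ge0}$. Let $F(Q)$ be the set of elements that lie in $S(z')$ for all $z'\in Q$. Let $A(Q)$ be the set of \emph{undecided} elements, which lie in $S(z')$ for some but not all $z'\in Q$. Let $\M_Q$ be the minor obtained by contracting $F(Q)$ and restricting to $A(Q)$. A query to $\M_Q$ costs one query to $\M$. We prove the next lemma in Appendix~\ref{app:box}.

\begin{restatable}{lemma}{BoxLemma}\label{lem:box}
Let $\M$ have $m$ elements, and let $Q$ be as above.
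\begin{enumerate}[(a),nosep]
\item For $z'\in Q$, the set $S(z')$ is the union of $F(Q)$ and the greedy set of $\M_Q$ for $z'$.
\item $F(Q)$ and $A(Q)$ can be computed with $O(m\log(m+1))$ queries.
\item If $\M$ has no loops, then $|A(Q)|\le2|T^-|+|T^+|$, where $T^\pm=\{e:|z_e-\theta_e(z\pm\rho)|\le\rho_e\}$.
\end{enumerate}
\end{restatable}

\paragraph{Matroid Intersection.}
We write $f_i$ and $S_i$ for the above notions in $\M_i$, and $P_i$ for the convex hull of $\{\one_S:S\in\I_i\}$. Let $\opt(v)$ be the maximum $v$-weight of a common independent set. Clearly $\opt(z_1+z_2)\le f_1(z_1)+f_2(z_2)$. If $x_i\in P_i$, then $x_1\wedge x_2\in P_1\cap P_2$.

\begin{theorem}[Edmonds~\cite{Edm70}]\label{thm:edmonds}
For all $x\in P_1\cap P_2$ and $v\in\R^V$ we have $\ip vx\le\opt(v)$.
\end{theorem}

A \emph{state} $(x,z)$ consists of vectors $z_1,z_2\in\R^V$ and points $x_1\in P_1$, $x_2\in P_2$. Each $x_i$ is stored as an explicit convex combination of independent sets. The \emph{imbalance} of the state is $b=x_2-x_1$, and its \emph{gap} is
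\[
\gap(x,z)=\sum_{i=1,2}\bigl(f_i(z_i)-\ip{z_i}{x_i}\bigr)\ \ge 0 .
\]

\paragraph{Entropy.}
Differential entropy $h$ is concave, is invariant under volume-preserving bijections, and is at most the logarithm of the volume of the support. The Kullback--Leibler divergence dominates the squared Hellinger distance, so for every event $T$,
\begin{equation}\label{eq:hellinger}
\KL(\mu\|\nu)\ge\bigl(\sqrt{\mu(T)}-\sqrt{\nu(T)}\bigr)^2 .
\end{equation}

Let $U:\R\to\R$ and $L>0$. A \emph{heat-bath step of width $L$} acts on a point $y\in\R$ as follows. Choose $\omega\in[0,L)$ uniformly and cut $\R$ into cells at the points $\omega+L\mathbb Z$. Then resample $y$ within its cell from the density proportional to $\exp(-U)$.

Suppose $y$ has law $\mu$, and let $\mu^\omega$ be the resulting law for a fixed $\omega$. The laws $\mu$ and $\mu^\omega$ give each cell the same mass, and the density of $\mu^\omega$ is a constant multiple of $\exp(-U)$ on each cell. Hence
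\begin{equation}\label{eq:drop}
\bigl(\E_\mu U-h(\mu)\bigr)-\bigl(\E_{\mu^\omega}U-h(\mu^\omega)\bigr)=\KL(\mu\|\mu^\omega).
\end{equation}
We call $\E_\omega\KL(\mu\|\mu^\omega)$ the \emph{dissipation} of the step. The next lemma says that a law with small dissipation at every scale cannot concentrate on a short interval. Its proof is in Appendix~\ref{app:density}.

\begin{restatable}{lemma}{DensityLemma}\label{lem:density}
Let $U$ be piecewise linear with at most three pieces and $|U'|\le2$. Let $\mu$ be a law on $\R$ with a density, let $0<\ell\le1/6$, and let $J\ge2$. Let $D_j$ be the dissipation of a heat-bath step of width $2^j\ell$. Then every interval $I$ of length $\ell$ satisfies
\[
\frac{\mu(I)}{\ell}\le C\Bigl(\frac1{2^J\ell}+\E_\mu|U'|+J\sum_{j=1}^J\frac{D_j}{2^j\ell}\Bigr),
\]
where $C$ is an absolute constant.
\end{restatable}

\section{The Momentum Algorithm}\label{sec:momentum}

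Both the fractional solution and its rounding come from the following lemma. The vector $v$ sets the speeds of the elements. Higher speeds cost more queries but disturb the imbalance less.

\begin{lemma}\label{lem:main}
Let $(x,z)$ be a state with imbalance $b$ and gap at most $\Gamma$, where $\Gamma>0$, and let $v\in\R^V_{>0}$. Put $\kappa=(\opt(v)+\ip v{|b|})/\Gamma$ and $J=\Theta(\log(n+n\|v\|_\infty/\Gamma))$. With $O(n\kappa J^3+nJ^5)$ queries in expectation, we can compute a state $(x',z')$ with imbalance $b'$ such that
\begin{enumerate}[(i),nosep]
\item $z_1'+z_2'=z_1+z_2$ and $|z_i'-z_i|\le5v$ for $i=1,2$;
\item $\gap(x',z')+6\ip v{|b'-b|}\le0.98\,\Gamma$.
\end{enumerate}
\end{lemma}

We take $J=\lceil C_1\log(n+n\|v\|_\infty/\Gamma)\rceil$ for a large constant $C_1$. The lemma is invariant under scaling $z$, $v$ and $\Gamma$ by a common factor, so we normalize $\Gamma=10^4nJ$. After this, $v_e\le10^4J\exp(J/C_1)$. By the choice of $C_1$, we may therefore assume that $n\le2^{J/2}$, that $v_e\le2^{J/2}$, and that $J$ exceeds any fixed constant. Set
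\[
N=nJ2^{J+1},\qquad \ell_e=\frac{2nv_e}{N}=\frac{v_e}{J2^J},\qquad \alpha=\frac1{24}.
\]

A \emph{position} $y\in\R^V$ represents the weights $(z_1-y,\,z_2+y)$. Let $s_1(y)$ and $s_2(y)$ be the indicator vectors of $S_1(z_1-y)$ and $S_2(z_2+y)$. For a position $y$ and a \emph{momentum} $p\in\R^V$, define
\[
\Phi(y)=\gap\bigl(x,(z_1-y,z_2+y)\bigr),\qquad g(y)=s_2(y)-s_1(y)-b,\qquad K(p)=\ip v{|p|}.
\]
The function $\Phi$ is convex and nonnegative, $\Phi(0)\le\Gamma$, and $g(y)$ is a subgradient at $y$ with $|g_e(y)|\le2$. By Fact~\ref{fact:greedy}(b), $\Phi$ is piecewise linear in each single coordinate. It has one breakpoint for each matroid, where the slope increases by $1$.

Algorithm~\ref{alg:momentum} describes the process. We first analyze it without regard to queries.

\begin{algorithm}[!htb]
\caption{One run of the momentum algorithm}\label{alg:momentum}
\DontPrintSemicolon
\KwIn{A state $(x,z)$, a bound $\Gamma$ on its gap, and speeds $v$, normalized as above.}
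For all $e$, draw $y^1_e\in[0,\min\{1,v_e\}]$ and $p^0_e\in[0,1/v_e]$ uniformly and independently.\;
\For{$t=1,\dots,N$}{
$p^t\gets p^{t-1}-g(y^t)/N$ and $y^{t+1}\gets y^t$. \tcp*{kick}
Draw $e\in V$ uniformly. Independently, draw $j=0$ with probability $1/2$, each $j\in\{1,\dots,J\}$ with probability $2^{-j}/(2J)$, and $j=\bot$ otherwise.\;
\If{$j=0$}{$y^{t+1}_e\gets y^t_e+\ell_e\sgn(p^t_e)$. \tcp*{drift}}
\If{$j\in\{1,\dots,J\}$}{Apply to $y^{t+1}_e$ a heat-bath step of width $2^j\ell_e$, where $U$ is $\Phi$ as a function of coordinate $e$.\;}
}
$\tilde y\gets\frac12y^{N+1}+\frac1{2N}\sum_{t=1}^Ny^t$.\;
\Return $z'=(z_1-\tilde y,\,z_2+\tilde y)$ and $x_i'=(1-\alpha)x_i+\frac\alpha N\sum_{t=1}^Ns_i(y^t)$ for $i=1,2$.\;
\end{algorithm}

Define the \emph{allowance} $a^t_e$ to be $2^j\ell_e$ if step $t$ draws $e$ and some $j\ne\bot$, and $0$ otherwise. The allowances of steps $t,t+1,\dots$ are independent of $(y^t,p^t)$. They are multiples of $\ell_e$ and satisfy
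\begin{equation}\label{eq:allow}
|y^{t+1}_e-y^t_e|\le a^t_e\le v_e/J,\qquad \E a^t_e=\ell_e/n=2v_e/N .
\end{equation}

By induction, $(y^t,p^t)$ has a bounded density with bounded support, so all entropies below are finite. Consider the conditional law of $y^t_e$ given $p^t$ and the other coordinates of $y^t$. We define two quantities, each an expectation over the conditioning:
\begin{itemize}
\item $D_{t,e,j}$ is the expected dissipation of a heat-bath step of width $2^j\ell_e$ on this law.
\item $\beta_{t,e}$ is the expected supremum of $\Pr[y^t_e\in I]/\ell_e$ under this law, over intervals $I$ of length $\ell_e$.
\end{itemize}
Thus, if $k\ge0$ is an integer, then $y^t_e$ falls in an interval of length $k\ell_e$ determined by the other coordinates with probability at most $k\ell_e\beta_{t,e}$.

The expected dissipation of step $t$ is $\sigma_t=\frac1{2nJ}\sum_{e}\sum_{j=1}^J2^{-j}D_{t,e,j}$. We apply Lemma~\ref{lem:density} to the conditional laws and take expectations. Since $2^J\ell_e=v_e/J$ and $v_e/(N\ell_e)=1/(2n)$, this gives
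\begin{equation}\label{eq:beta}
\frac1N\sum_ev_e\beta_{t,e}\le C\Bigl(\frac{nJ}N+\frac1N\,\E\ip v{|g(y^t)|}+J^2\sigma_t\Bigr).
\end{equation}

We first bound the energy $H_t=\Phi(y^{t+1})+K(p^t)$ together with the total dissipation.

\begin{lemma}\label{lem:energy}
For $0\le t\le N$ we have $\E H_t+\frac12\sum_{s\le t}\sigma_s\le\Gamma+4nJ=1.0004\,\Gamma$.
\end{lemma}

\begin{proof}
Let $h_t$ be the entropy of $(y^{t+1},p^t)$. We follow the free energy $\mathcal F_t=\E H_t-h_t$ through step $t$.

The kick translates $p$ by a function of $y$, so it preserves volume and entropy. By convexity of $K$,
\[
K(p^t)-K(p^{t-1})\le-\frac1N\sum_ev_e\sgn(p^t_e)\,g_e(y^t).
\]
A drift of $e$ translates $y$ by a function of $p$, so it also preserves entropy. It raises $\Phi$ by $\ell_e\sgn(p^t_e)g_e(y^t)$, plus at most $2\ell_e$ if $y^t_e$ is within $\ell_e$ of one of its two breakpoints. The latter event has probability at most $4\ell_e\beta_{t,e}$. The drift of $e$ is drawn with probability $1/(2n)$, and $\ell_e/(2n)=v_e/N$. Hence the first-order terms of the drifts cancel the bound for the kick.

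A heat-bath step leaves the law of the other coordinates unchanged. By~\eqref{eq:drop}, it lowers the free energy by $D_{t,e,j}$ on average over $\omega$. Finally, mixing over the choices of $e$, $j$ and $\omega$ can only increase entropy. Therefore
\[
\mathcal F_t-\mathcal F_{t-1}\le\frac8N\sum_ev_e\ell_e\beta_{t,e}-\sigma_t\le\frac nN-\frac{\sigma_t}2 .
\]
The second inequality uses~\eqref{eq:beta}, the bounds $\ell_e\le2^{-J/2}/J$ and $\ip v{|g|}\le2n2^{J/2}$, and that $J$ is large. Summing gives
\[
\E H_t+\tfrac12\textstyle\sum_{s\le t}\sigma_s\le\E H_0+n+(h_t-h_0).
\]

We have $H_0\le\Gamma+3n$. The initial law is uniform on a box. Throughout the run, $y_e$ moves by at most $Nv_e$ and $p_e$ by at most $2$. Since $N\le2^{2J}$,
\[
h_t-h_0\le\sum_e\bigl(\log(1+2N\max\{1,v_e\})+\log(1+4v_e)\bigr)\le3nJ .
\]
As $J\ge4$, the lemma follows.
\end{proof}

Next we show that a run makes progress. If the potential energy stays low, the averaged position is an improvement. If it stays high, the momenta are small, and the averaged greedy sets are an improvement. The output mixes the two.

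\begin{lemma}\label{lem:progress}
With probability at least $1/100$, the output of Algorithm~\ref{alg:momentum} satisfies (i) and (ii) of Lemma~\ref{lem:main}.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $\sum_ta^t_e\le4v_e$ for all $e$. By~\eqref{eq:allow} and a Chernoff bound, $\mathcal E$ fails with probability at most $n\exp(-2J/3)\le1/100$. On $\mathcal E$ we have $|y^t-\tilde y|\le4v$ for all $t$, and $|\tilde y|\le5v$. This gives (i).

Summing the kicks gives
\begin{equation}\label{eq:momentum}
\frac1N\sum_{t=1}^Ng(y^t)=p^0-p^N .
\end{equation}
Hence $b'-b=\alpha(p^0-p^N)$, and $\ip v{|b'-b|}\le\alpha(K(p^0)+K(p^N))$.

The gap is affine in $x$. For the pair $(s_1(y^t),s_2(y^t))$ and the weights $z'$, it equals $\Phi(\tilde y)-\Phi(y^t)+\ip{g(y^t)}{y^t-\tilde y}$. Write $\bar\Phi=\frac1N\sum_{t=1}^N\Phi(y^t)$. By convexity, $\Phi(\tilde y)\le\frac12\Phi(y^{N+1})+\frac12\bar\Phi$, so
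\[
\gap(x',z')\le\tfrac12\Phi(y^{N+1})+(\tfrac12-\alpha)\bar\Phi+\alpha\sum_{t=1}^N\ip{p^{t-1}-p^t}{y^t-\tilde y}.
\]
Summation by parts turns the last sum into
\[
\ip{p^0}{y^1-\tilde y}-\ip{p^N}{y^{N+1}-\tilde y}+\sum_{t=1}^N\ip{p^t}{y^{t+1}-y^t}.
\]
Thus, on $\mathcal E$, the left side of (ii) is at most the nonnegative random variable
\[
Z=\tfrac12\Phi(y^{N+1})+(\tfrac12-\alpha)\bar\Phi+\alpha\Bigl(10K(p^0)+10K(p^N)+\sum_{t=1}^N\ip{|p^t|}{a^t}\Bigr).
\]
Since $a^t$ is independent of $p^t$, equation~\eqref{eq:allow} gives
\[
\E\sum_{t=1}^N\ip{|p^t|}{a^t}=\frac2N\sum_{t=1}^N\E K(p^t)\le2\,\E K(p^N)+\frac2N\sum_{t=0}^{N-1}\E K(p^t).
\]
We have $12\alpha=\frac12$, $2\alpha\le\frac12-\alpha$, and $K(p^0)\le n$. By Lemma~\ref{lem:energy},
\[
\E Z\le\tfrac12\E H_N+(\tfrac12-\alpha)\frac1N\sum_{t=0}^{N-1}\E H_t+n\le\tfrac{23}{24}\cdot1.0004\,\Gamma+n\le0.96\,\Gamma .
\]
By Markov's inequality, $Z\le0.98\,\Gamma$ with probability at least $1/49$. The lemma follows because $1/49-1/100>1/100$.
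\end{proof}

\paragraph{Query Complexity.}
We now implement a run so that most of its $N$ steps need no query. The cost is governed by $B=\frac1N\sum_{t,e}v_e\beta_{t,e}$.

\begin{claim}\label{claim:B}
$B=O((\kappa+J^2)\,nJ)$.
\end{claim}

\begin{proof}
Let $\bar s_i=\frac1N\sum_ts_i(y^t)\in P_i$. By~\eqref{eq:momentum}, $\bar s_2-\bar s_1=b+p^0-p^N$. We use $|g|\le s_1+s_2+|b|$, the identity $\bar s_1+\bar s_2=2(\bar s_1\wedge\bar s_2)+|\bar s_2-\bar s_1|$, and Theorem~\ref{thm:edmonds}. These give
\[
\frac1N\sum_t\ip v{|g(y^t)|}\le2\,\opt(v)+2\ip v{|b|}+K(p^0)+K(p^N).
\]
By Lemma~\ref{lem:energy}, the right side has expectation $O((\kappa+1)\Gamma)$, and $\sum_t\sigma_t=O(\Gamma)$. Now sum~\eqref{eq:beta} over $t$ and recall that $\Gamma=O(nJ)$.
\end{proof}

\begin{lemma}\label{lem:simulate}
Algorithm~\ref{alg:momentum} can be implemented with $O(J^2(n+B))$ queries in expectation.
\end{lemma}

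\begin{proof}
Draw all pairs $(e,j)$ in advance, so that all allowances are known. Let $q^*=\lceil\log_2N\rceil=O(J)$, and draw an independent uniform offset $o\in\{1,\dots,2^{q^*}\}$. For $0\le q\le q^*$, cut the sequence $1,\dots,N$ before every $t\equiv o\pmod{2^q}$, and call the pieces the \emph{blocks of level $q$}. Together with a root that contains all steps, the blocks form a tree. Each node has at most two children, and the leaves are the single steps.

We treat each matroid separately and describe $\M_2$. For $\M_1$, replace $z_2+y^t$ by $z_1-y^t$. A block that starts at step $t$ is assigned the box $Q$ with center $z_2+y^t$ and radii $\rho=\sum_sa^s$, summed over the steps of the block. By~\eqref{eq:allow}, this box is contained in the box of its parent, if the parent is not the root.

The root holds the whole matroid. When the run reaches the start of a block, we compute $F(Q)$ and $A(Q)$ inside the minor held by its parent, and the block then holds $\M_Q$. This is correct by Lemma~\ref{lem:box}(a). If the parent's minor has $m$ elements, it costs $O(m\log n)$ queries by Lemma~\ref{lem:box}(b). In particular, it costs nothing when $m=0$.

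At the leaf for step $t$, we obtain $s_2(y^t)$ by running the greedy algorithm in $\M_Q$. For a heat-bath step on $e$, the cell lies inside the box of the leaf. If $e$ is not undecided, its membership in the greedy set is constant on the cell. Otherwise it changes at the threshold of $e$ in $\M_Q$, which one more greedy scan finds. So $O(|A(Q)|)$ queries per matroid determine $\Phi$ on the cell up to an additive constant, which is all that the step needs.

It remains to show that the sum of $|A(Q)|$ over the blocks of one level $q$ has expectation $O(n+B)$. The first block contributes at most $n$. Each $t>1$ starts a block with probability $2^{-q}$. Condition on the offset and on the radii $\rho$ of this block. Both are independent of $(y^t,p^t)$.

The thresholds $\theta_e(z_2+y^t\pm\rho)$ do not depend on $y^t_e$, and $\rho_e$ is a multiple of $\ell_e$. Hence $e$ belongs to each of the sets $T^\pm$ of Lemma~\ref{lem:box}(c) with probability at most $2\rho_e\beta_{t,e}$. The conditional expectation of $|A(Q)|$ is therefore at most $6\sum_e\rho_e\beta_{t,e}$. For every offset, $\E\rho_e\le2^q\cdot2v_e/N$. So level $q$ contributes at most
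\[
n+\sum_t2^{-q}\cdot6\sum_e\frac{2^{q+1}v_e}{N}\,\beta_{t,e}=n+12B .
\]
There are $O(J)$ levels and $\log n=O(J)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Conditions (i) and (ii) can be checked with $O(n)$ queries. Repeat Algorithm~\ref{alg:momentum} independently until they hold. By Lemma~\ref{lem:progress}, this takes at most $100$ runs in expectation. By Claim~\ref{claim:B} and Lemma~\ref{lem:simulate}, each run uses $O(n\kappa J^3+nJ^5)$ queries in expectation.
\end{proof}

\subsection{A Fractional Solution}\label{sec:fractional}

From now on let $\Lambda=\log(n/\eps)$ and $\delta=c\,\eps/\Lambda^2$, where $c>0$ is a small constant. Every call to Lemma~\ref{lem:main} below has $\kappa=O(1/\delta)$ and $\|v\|_\infty/\Gamma=O(1/\delta)$. Each call therefore has $J=O(\Lambda)$ and uses $O(n\Lambda^5/\eps)$ queries in expectation.

\begin{lemma}\label{lem:fractional}
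With $O(\Lambda)$ calls to Lemma~\ref{lem:main}, we can compute a state with $x_1=x_2$, $z_1+z_2=w$, $0\le z_i\le w$, and gap at most $\delta\ip w{x_1}$.
\end{lemma}

\begin{proof}
We maintain the first three conditions, starting from $x_1=x_2=0$, $z_1=w$ and $z_2=0$. Under them the gap equals $f_1(z_1)+f_2(z_2)-\ip w{x_1}$, which is at least $\opt(w)-\ip w{x_1}$. There are no loops, so $\|w\|_\infty\le\opt(w)$, and the initial gap is at most $n\cdot\opt(w)$.

While the gap $\Gamma$ exceeds $\delta\ip w{x_1}$, we have $\Gamma\ge\delta\,\opt(w)/2$. We then call Lemma~\ref{lem:main} with $v=w$, so that $\kappa\le2/\delta$. It returns a state with $|z_i'|\le6w$.

Replace both $x_1'$ and $x_2'$ by $x_1'\wedge x_2'$. This needs no queries, since we only remove elements from stored sets, splitting their coefficients where necessary. The gap rises by at most $6\ip w{|b'|}$, so by (ii) it is now at most $0.98\,\Gamma$.

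Finally, whenever $z_i'(e)<0$, reset it to $0$ and reset the other weight of $e$ to $w_e$. This increases neither $f_1$ nor $f_2$, and it restores $0\le z_i\le w$. The loop ends after $O(\log(n/\delta))$ iterations.
\end{proof}

\subsection{Rounding}\label{sec:rounding}

Start from the state of Lemma~\ref{lem:fractional}, and scale so that $\ip w{x_1}=1$. Record the value $\mathsf{UB}=f_1(z_1)+f_2(z_2)$. Then
\begin{equation}\label{eq:UB}
1\le\opt(w)\le\mathsf{UB}\le1+\delta,\qquad\|w\|_\infty\le2 .
\end{equation}

We use Lemma~\ref{lem:main} to make the gap extremely small at the price of a slight imbalance. Given a bound $\Gamma$ on the gap, a \emph{cooling step} calls the lemma with $v=\Gamma w/\delta$ and replaces $\Gamma$ by $0.98\,\Gamma$. It raises $\ip w{|b|}$ by at most $\delta$. It has $\kappa\le3/\delta$ as long as $\ip w{|b|}\le1$. Any number of consecutive cooling steps, starting from the bound $\Gamma$, move each $z_i$ by at most $250\,\Gamma w/\delta$ and preserve $z_1+z_2$.

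\paragraph{Breaking Ties.}
Add a symbol $*$ with $z_1(*)=z_2(*)=0$. For $i=1,2$ we maintain a partition $\mathcal P_i$ of $V\cup\{*\}$ into \emph{classes}. Initially each partition has a single class. The \emph{tie graph} is the bipartite multigraph whose nodes are the classes of $\mathcal P_1$ and $\mathcal P_2$, and in which each $e\in V$ is an edge joining its two classes.

Let $\lambda=\delta(4n)^{-17}$, $\Gamma_k=\delta\lambda^{2k}$, and $R=\lceil2\log_2(10n)\rceil$. For $k=0,\dots,R-1$, round $k$ does the following.
\begin{enumerate}
\item Add independent uniform noise from $[0,\Gamma_k/n]$ to each coordinate of $z_2$.
\item Starting from the bound $2\Gamma_k$, perform cooling steps until the bound is at most $\Gamma_{k+1}$.
\item For $i=1,2$, sort $V\cup\{*\}$ by $z_i$. Form the new $\mathcal P_i$ by cutting between consecutive members whose values differ by at least $\Gamma_{k+1}/\lambda=\lambda\Gamma_k$.
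\end{enumerate}
Round $k$ starts with gap at most $\Gamma_k$, and the noise adds at most $\Gamma_k$, so Step~2 starts from a valid bound.

At the start of the round, consecutive classes are at least $\Gamma_k/\lambda$ apart. During the round each weight moves by at most $\Gamma_k+1000\,\Gamma_k/\delta\le\Gamma_k/(4\lambda)$. Hence the new partitions refine the old ones, and the new tie graph arises from the old one by splitting nodes.

There are $O(\log n\cdot\log(n/\delta))$ cooling steps in total. By choosing $c$ small, we can therefore ensure that throughout
\begin{equation}\label{eq:imbalance}
\ip w{|b|}\le c'\eps,\qquad \delta\le c'\eps,
\end{equation}
for any desired constant $c'\in(0,1)$. Summing the movements over all rounds, the final state satisfies
\begin{equation}\label{eq:final}
w_e\le z_1(e)+z_2(e)\le w_e+2\delta/n,\qquad|z_i(e)|\le1001\,w_e+2\delta/n .
\end{equation}

\begin{lemma}\label{lem:forest}
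After $R$ rounds, the tie graph is a forest with probability at least $9/10$.
\end{lemma}

\begin{proof}
Let $m$ and $m'$ be the dimensions of the cycle space of the tie graph before and after round $k$. Splitting nodes can only shrink the cycle space, so $m'\le m\le n$. We condition on the earlier rounds and show that, if $m\ge1$, then $\Pr[m'>m/2]\le1/8$. This gives $\E m'\le\frac23m$, and the lemma follows because $n(2/3)^R\le1/10$.

We first count the possible outcomes of the round. Every new cycle uses only edges of the $2$-core of the old graph. In this core $\sum(\deg-2)\le2m$, so the nodes of degree at least three have total degree at most $6m$. The edges of the core therefore form at most $4m$ \emph{threads}. At most $3m$ threads are walks whose ends have degree at least three and whose inner nodes have degree two. At most $m$ threads are components that are plain cycles.

Call a thread \emph{broken} if the splitting separates the two core edges at one of its degree-two nodes. No edge of a broken thread lies on a new cycle. The cycles of the new graph are thus determined by a \emph{pattern} with two parts: the set of broken threads, and the grouping into new nodes of the at most $6m$ edge-ends at nodes of degree at least three. There are at most $2^{4m}(2n)^{6m}\le(4n)^{6m}$ patterns.

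A new class has $z_i$-diameter at most $n\lambda\Gamma_k$. Consecutive edges of a cycle share a class of $\mathcal P_1$ and a class of $\mathcal P_2$ in turn. So along any new cycle, the alternating sum of $z_1+z_2$ has absolute value at most $n^2\lambda\Gamma_k$. Moreover, $z_1+z_2$ equals its value before the round plus the noise.

Fix a pattern with $m'>m/2$, and choose $m'$ fundamental cycles for it. Each of them contains an edge that is in none of the others. Condition on the noise of all remaining edges. The $m'$ alternating sums are then independent, and each is small enough with probability at most
\[
\frac{2n^2\lambda\Gamma_k}{\Gamma_k/n}=2n^3\lambda\le(4n)^{-14}.
\]
A union bound over the patterns gives $\Pr[m'>m/2]\le(4n)^{6m}(4n)^{-7m}\le1/8$.
\end{proof}

\paragraph{From a Forest to an Independent Set.}
The last step uses no queries beyond one greedy run per matroid.

\begin{lemma}\label{lem:sample}
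If the final tie graph is a forest, we can sample an $S\in\I_1\cap\I_2$ with $\E\,w(S)\ge\ip w{x_1\wedge x_2}-\delta$.
\end{lemma}

\begin{proof}
Order the classes of $\mathcal P_i$ by their $z_i$-values. Consecutive classes are at least $\Delta=\Gamma_R/\lambda$ apart. For a class $C$, let $C^{\ge}$ be the set of elements in $C$ or in a higher class. Call $T\in\I_i$ \emph{conforming} if it avoids all classes below that of $*$, and if $T\cap C^\ge$ spans $C^\ge$ for every class $C$ above that of $*$. The greedy set is conforming and reveals the ranks of these sets $C^\ge$, so we can test this property by counting.

If $T$ is not conforming, then $z_i(T)\le f_i(z_i)-\Delta$. Indeed, an element of a class below that of $*$ can be dropped, gaining at least $\Delta$. An element of $C^\ge$ that is not spanned by $T\cap C^\ge$ can be added, or swapped for an element outside $C^\ge$, again gaining at least $\Delta$.

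The gap is at most $\Gamma_R$, so the nonconforming sets have total coefficient at most $\lambda$ in $x_i$. Discard them and renormalize. This gives a distribution $\mathcal D_i$ on conforming sets whose mean $\hat x_i$ differs from $x_i$ by at most $\lambda$ in each coordinate.

For each class $C\in\mathcal P_i$ we sample a set $X_C$ distributed as $T\cap C$ with $T\sim\mathcal D_i$. Root every tree of the forest and sample the root first. Suppose that $C'$ is a child of $C$ along the edge $e$, and that $X_C$ has been sampled. Draw the indicator of $e\in X_{C'}$ conditionally on that of $e\in X_C$, using the coupling in which both equal one with probability $\min\{\hat x_1(e),\hat x_2(e)\}$. Then draw $X_{C'}$ conditionally on this indicator. By induction, every $X_C$ has the intended law.

By the definition of conforming sets, $X_C$ is independent in the matroid obtained from $\M_i$ by contracting all higher classes. Hence $X_i=\bigcup_{C\in\mathcal P_i}X_C$ is independent in $\M_i$. The set $S=X_1\cap X_2$ contains each $e$ with probability $\min\{\hat x_1(e),\hat x_2(e)\}$. The loss compared with $\ip w{x_1\wedge x_2}$ is at most $2n\lambda\le\delta$.
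\end{proof}

We can now prove the main theorems.

\Weighted*

\begin{proof}
Run Lemma~\ref{lem:fractional} and then the $R$ rounds above. The final state has gap at most $\delta$. By~\eqref{eq:final} and~\eqref{eq:imbalance},
\begin{align*}
\opt(w)&\le f_1(z_1)+f_2(z_2)\le\delta+\ip{z_1}{x_1}+\ip{z_2}{x_2}\\
&\le\delta+\ip{z_1+z_2}{x_1\wedge x_2}+\sum_e\max_i|z_i(e)|\cdot|b_e|
\ \le\ \ip w{x_1\wedge x_2}+O(c'\eps).
\end{align*}
By Lemma~\ref{lem:forest}, the tie graph is a forest with probability at least $9/10$. In that case, for small enough $c'$, Lemma~\ref{lem:sample} gives a common independent set $S$ with $\E[\opt(w)-w(S)]\le\eps\,\opt(w)/10$. By Markov's inequality, $w(S)\ge(1-\eps/2)\opt(w)$ with probability at least $4/5$. By~\eqref{eq:UB}, this implies $w(S)\ge(1-\eps)\mathsf{UB}$.

We output $S$ if $w(S)\ge(1-\eps)\mathsf{UB}$. Otherwise, or if the tie graph is not a forest, we repeat the rounding. The output is always correct because $\mathsf{UB}\ge\opt(w)$, and the expected number of attempts is constant. Each attempt makes $O(\Lambda^2)$ calls to Lemma~\ref{lem:main}, so the expected number of queries is $O(n\Lambda^7/\eps)$.
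\end{proof}

\Unweighted*

\begin{proof}
Apply Theorem~\ref{thm:weighted} with unit weights. We may assume $1/(n+1)\le\eps\le1/2$, since $\eps=1/(n+1)$ already forces an optimal solution. Then $\log(n/\eps)=O(\log n)$.
\end{proof}

\begin{thebibliography}{WSF+26}
\small
\bibitem[BBMN21]{BBMN21} J.~Blikstad, J.~van den Brand, S.~Mukhopadhyay, and D.~Nanongkai. Breaking the quadratic barrier for matroid intersection. STOC 2021.
\bibitem[Bli21]{Bli21} J.~Blikstad. Breaking $O(nr)$ for matroid intersection. ICALP 2021.
\bibitem[BT25]{BT25} J.~Blikstad and T.-W.~Tu. Efficient matroid intersection via a batch-update auction algorithm. SOSA 2025. arXiv:2410.14901.
\bibitem[CLS+19]{CLSSW19} D.~Chakrabarty, Y.~T.~Lee, A.~Sidford, S.~Singla, and S.~C.~Wong. Faster matroid intersection. FOCS 2019.
\bibitem[DG26]{DG26} A.~Dudeja and M.~Grilnberger. A weighted-to-unweighted reduction for matroid intersection. IPCO 2026. arXiv:2602.15702.
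\bibitem[Edm70]{Edm70} J.~Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 1970.
\bibitem[EN26]{EN26} A.~Ene and H.~L.~Nguyen. A faster scaling algorithm for maximum weight matroid intersection. arXiv:2611.15822, 2026.
\bibitem[Epp94]{Epp94} D.~Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{J.~Algorithms} 17(2), 1994.
\bibitem[FGT16]{FGT16} S.~Fenner, R.~Gurjar, and T.~Thierauf. Bipartite perfect matching is in quasi-NC. STOC 2016.
\bibitem[Fra81]{Fra81} A.~Frank. A weighted matroid intersection algorithm. \emph{J.~Algorithms} 2(4), 1981.
\bibitem[FW25]{FW25} Q.~Fu and A.~Wibisono. Hamiltonian descent algorithms for optimization: accelerated rates via randomized integration time. arXiv:2505.12553, 2025.
\bibitem[GT17]{GT17} R.~Gurjar and T.~Thierauf. Linear matroid intersection is in quasi-NC. STOC 2017.
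\bibitem[HK26]{HK26} C.-C.~Huang and Y.~Kobayashi. Auction-based algorithms for matroid intersection: near-linear query complexity and constant-pass semi-streaming. arXiv:2609.38685, 2026.
\bibitem[MVV87]{MVV87} K.~Mulmuley, U.~V.~Vazirani, and V.~V.~Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7(1), 1987.
\bibitem[NDL20]{NDL20} A.~Nishimura, D.~B.~Dunson, and J.~Lu. Discontinuous Hamiltonian Monte Carlo for discrete parameters and discontinuous likelihoods. \emph{Biometrika} 107(2), 2020.
\bibitem[Ngu19]{Ngu19} H.~L.~Nguyen. A note on Cunningham's algorithm for matroid intersection. arXiv:1904.04129, 2019.
\bibitem[Qua24]{Qua24} K.~Quanrud. Adaptive sparsification for matroid intersection. ICALP 2024.
\bibitem[Ter26]{Ter26} T.~Terao. A faster auction algorithm for weighted matroid intersection. arXiv:2610.00920, 2026.
\bibitem[WSF+26]{WSFMWW26} X.~Wang, V.~Srinivasan, Q.~Fu, S.~Mitra, A.~Wilson, and A.~Wibisono. Accelerated convex optimization via Hamiltonian dynamics with deterministic integration time. arXiv:2606.17260, 2026.
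\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:box}}\label{app:box}

\BoxLemma*

\begin{proof}
(a) We have $F(Q)\subseteq S(z')\subseteq F(Q)\cup A(Q)$. Run the greedy algorithm in $\M_Q$ and argue by induction along the order. An element of $S(z')\cap A(Q)$ is accepted, because $S(z')$ is independent. Any other element of $A(Q)$ has nonpositive weight or is spanned by earlier elements of $S(z')$, so it is rejected.

(b) Let $z^\pm=z\pm\rho$ and $S^\pm=S(z^\pm)$, and compute both sets. Let $\hat z^e$ be $z^-$ with coordinate $e$ raised to $z^+_e$. Let $\check z^e$ be $z^+$ with coordinate $e$ lowered to $z^-_e$. By Fact~\ref{fact:greedy}(a), $e$ lies in some greedy set of the box if and only if $e\in S(\hat z^e)$. It lies in all of them if and only if $e\in S(\check z^e)$.

For the first test we may assume $z^+_e>0$. The elements before $e$ under $\hat z^e$ have positive weight and form a prefix $T$ of the order of $z^-$. This prefix is spanned by $S^-\cap T$, so one query decides the test.

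For the second test we may assume $e\in S^+$ and $z^-_e>0$. Let $T$ be the set of elements before $e$ under $\check z^e$. Then $T\cup\{e\}$ is a prefix of the order of $z^+$, and its elements have positive weight. We claim that $T$ spans $e$ if and only if some $u\in T\setminus S^+$ has $e$ in its fundamental circuit with respect to $S^+$. If there is such a $u$, its circuit lies in $T\cup\{e\}$. If there is none, then $S^+\setminus\{e\}$ spans $T$ but not $e$.

So it suffices to find, for each $e\in S^+$, the first $u$ whose fundamental circuit contains $e$. Scan the elements $u\notin S^+$ of positive weight in order. For $Y\subseteq S^+$, the set $(S^+\setminus Y)\cup\{u\}$ is independent exactly when $Y$ meets the circuit of $u$. Binary search thus finds an unmarked element of $S^+$ in this circuit with $O(\log(m+1))$ queries, or one query shows that there is none. We mark the element found and repeat. Each element is marked at most once, which gives the bound.

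(c) Let $e$ be undecided. Then $e\in S(\hat z^e)$ and $e\notin S(\check z^e)$. By Fact~\ref{fact:greedy}(b), $z^+_e\ge\theta_e(z^-)$ and $z^-_e\le\theta_e(z^+)$. There are three cases.
\begin{itemize}[nosep]
\item If $e\notin S^-$, then also $z^-_e\le\theta_e(z^-)$, so $e\in T^-$.
\item If $e\in S^+$, then also $z^+_e\ge\theta_e(z^+)$, so $e\in T^+$.
\item Otherwise $e\in S^-\setminus S^+$.
\end{itemize}
By Fact~\ref{fact:greedy}(c), $|S^-\setminus S^+|\le|S^+\setminus S^-|$. Every $u\in S^+\setminus S^-$ satisfies $z^-_u\le\theta_u(z^-)\le\theta_u(z^+)\le z^+_u$, and so it lies in $T^-$. Hence the third case covers at most $|T^-|$ elements.
\end{proof}

\section{Proof of Lemma~\ref{lem:density}}\label{app:density}

\DensityLemma*

\begin{proof}
Add a constant to $U$ so that it vanishes at the left end of $I$, and let $\pi$ be the measure with density $\exp(-U)$. Extend $I$ to the right to an interval $W$, stopping as soon as $|W|=2^{J-1}\ell$ or $\int_W|U'|=1$. Here $|\cdot|$ denotes length. On $W$ the density of $\pi$ lies between $1/3$ and $3$. For an interval $T$, put $\phi(T)=\sqrt{\mu(T)/\pi(T)}$.

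We first compare nested intervals $T\subseteq T'\subseteq W$ with $|T|\ge\ell$ and $|T'|\le2|T|$. Let $j$ be the smallest integer with $2^j\ell\ge2|T'|$. Then $1\le j\le J$ and $\pi(T)\ge2^j\ell/24$.

In a heat-bath step of width $2^j\ell$, the interval $T'$ lies in a single cell $Y$ with probability at least $1/2$. For such an $\omega$ and for $X\in\{T,T'\}$, we have $\mu^\omega(X)=\phi(Y)^2\pi(X)$. So~\eqref{eq:hellinger} gives
\[
\pi(X)\bigl(\phi(X)-\phi(Y)\bigr)^2\le\KL(\mu\|\mu^\omega).
\]
By the triangle inequality, $\pi(T)(\phi(T)-\phi(T'))^2\le4\,\KL(\mu\|\mu^\omega)$. Averaging over $\omega$ gives
\[
\bigl(\phi(T)-\phi(T')\bigr)^2\le192\,\frac{D_j}{2^j\ell}.
\]

Any interval $T\subseteq W$ with $|T|\ge\ell$ can be grown to $W$ by doubling its length in every step except possibly the last. This uses each $j$ at most twice. Apply this to both $I$ and $T$, and use the Cauchy--Schwarz inequality. We obtain
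\[
\frac{\mu(I)}\ell\le3\phi(I)^2=O\Bigl(\frac{\mu(T)}{|T|}+J\sum_{j=1}^J\frac{D_j}{2^j\ell}\Bigr).
\]

It remains to choose $T$. If $|W|=2^{J-1}\ell$, take $T=W$, so that $\mu(T)/|T|\le2/(2^J\ell)$. Otherwise $\int_W|U'|=1$, and $U$ has a linear piece $T\subseteq W$ whose slope $s$ satisfies $|s|\cdot|T|\ge1/3$. Then $|T|\ge1/6\ge\ell$, and $\mu(T)/|T|\le3|s|\,\mu(T)\le3\,\E_\mu|U'|$.
\end{proof}

\end{document}
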